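# Purely absolutely continuous spectrum and power-law localization for long-range quasi-periodic operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that discrete quasi-periodic Schrödinger operators on $\mathbb Z^d$ with a small Gevrey potential $v(x_1+n_1\omega_1,\dots,x_d+n_d\omega_d)$ have purely absolutely continuous spectrum, for most frequencies and every phase. For one-dimensional long-range operators we obtain the same conclusion for every Diophantine frequency and finitely smooth data. This proves a conjecture of Y. Shi in a stronger form. For the duals of the latter operators we prove localization with power-law hopping and general potentials of finite type.

## 1. Introduction

Write $\mathbb T=\mathbb R/\mathbb Z$, $e(t)=e^{2\pi it}$, $|k|=\max_i|k_i|$ and $\langle k\rangle=1+|k|$. Let $f:\mathbb T^b\to\mathbb R$ and $v:\mathbb T^d\to\mathbb R$ have summable Fourier coefficients, and let $\mathcal T_f,\mathcal T_v$ be convolution with these coefficients. For a real $b\times d$ matrix $\Omega$ and $|\lambda|\le1$, consider the Aubry dual families

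$$\widetilde H_\theta=\lambda\mathcal T_v+f(\theta+\Omega k)\ \text{ on }\ell^2(\mathbb Z^d),\qquad H_x=\mathcal T_f+\lambda v(x+\Omega^{T}n)\ \text{ on }\ell^2(\mathbb Z^b).$$

We study two cases, with $\omega\in\mathbb T^d$.

* The **multi-phase model** has $b=d$ and $\Omega=\operatorname{diag}(\omega)$. We call $f$ *non-degenerate* if it is non-constant on every line parallel to a coordinate axis.
* The **one-phase model** has $b=1$ and $\Omega k=k\cdot\omega$. Here we write $g$ for $f$. The operator $\widetilde H$ is the multi-phase one with potential $g(\theta_1+\dots+\theta_d)$, while $H_x$ acts on $\ell^2(\mathbb Z)$.

### Previous results

Shi [S], extending [B07, JLS], assumes that $f$ is analytic and non-degenerate and that

$$|\hat v_k|\le e^{-\rho|k|^\gamma},\qquad \rho>0,\ 0<\gamma\le1.\tag{1.1}$$

For small $\lambda$ and $\omega$ outside a set of small measure, he proves that $\widetilde H_\theta$ has pure point spectrum (Theorem 1.1). In the one-phase model he proves that $H_x$ has no eigenvalues (Theorem 1.2) and that its spectrum has positive measure (Theorem 1.3). In Remark 1.2 he conjectures that $H_x$ is purely absolutely continuous (a.c.).

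To my knowledge, the best other results are as follows.

* **A.c. spectrum in dimension at least two.** Bourgain constructed extended states, and Krüger [K] proved that *some* a.c. spectrum exists. In the continuum, Karpeshina, Parnovski and Shterenberg [KPS] proved that the a.c. spectrum generically contains a half-line. These results do not exclude singular continuous spectrum.
* **A.c. spectrum in dimension one.** For $g=2\cos2\pi\theta$, purity is due to Eliasson [E92] for analytic $v$ (in the continuum) and to Cai [C] for finitely smooth $v$. For analytic $v$, Wang, Xu and Zhou [WXZ] prove purity for *almost every* phase when $g$ is a trigonometric polynomial. They reach all phases for finite-range duals of type I operators, and state the case of a higher-dimensional centre as open. For general analytic $g$ they prove existence of a.c. spectrum, but not purity.
* **Density of states.** In the one-phase model with analytic $g,v$, absolute continuity was proved by Li, Wang, You and Zhou [LWYZ], after [WXYZ].
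* **Localization.** For general one-phase analytic potentials and fixed Diophantine frequency, see [E97, CSZ, LWYZ]. There the hopping decays at least exponentially. Power-law hopping has been treated for cosine-type potentials [SW, CLSW] and monotone potentials [CSW].

### New results

Our first theorem has exactly the hypotheses of [S, Theorem 1.1].

**Theorem A.** In the multi-phase model, let $f$ be analytic and non-degenerate and let $v$ satisfy (1.1). There are $\lambda_0>0$ and sets $\mathcal G_\lambda\subset\mathbb T^d$, with $\operatorname{mes}\mathcal G_\lambda\to1$ as $\lambda\to0$, such that for $0<\lambda\le\lambda_0$ and $\omega\in\mathcal G_\lambda$:

1. $H_x$ has purely a.c. spectrum for **every** $x\in\mathbb T^d$.
2. The density of states measure of $\widetilde H$ is absolutely continuous.
3. $\operatorname{mes}\big(\operatorname{spec}H_x\,\triangle\,f(\mathbb T^d)\big)\to0$ as $\lambda\to0$, uniformly in $\omega\in\mathcal G_\lambda$ and $x$.

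Taking $f=\sum_i2\cos2\pi\theta_i$ shows that the Schrödinger operator $\Delta+\lambda v(x_1+n_1\omega_1,\dots,x_d+n_d\omega_d)$ is purely a.c., in every dimension.

In the one-phase model we also weaken the hypotheses. Let $\mathcal W^s$ be the class of functions with $\sum\langle k\rangle^s|\hat v_k|<\infty$. For integer $s$ it contains $C^{s+d}(\mathbb T^d)$. Let

$$DC(\kappa,\tau)=\{\omega:\operatorname{dist}(k\cdot\omega,\mathbb Z)\ge\kappa|k|^{-\tau}\text{ for all }k\ne0\}.$$

We say that $g$ has **type $m$** if $\mathbb T$ is a finite union of closed arcs $I_i$ such that $g^{(r_i)}$ has no zero on $I_i$, where $r_i\ge1$ and $\sum r_i\le m$. Necessarily $m\ge2$. Every non-constant analytic function and every Morse function has type $m$ for some $m$.

Given $m,d,\tau$, there is $s_0=s_0(m,d,\tau)$ for which the next two theorems hold. In both, $g\in\mathcal W^{s_0}$ has type $m$, $v\in\mathcal W^{s_0}$, and $|\lambda|\le\lambda_0(g,v,\kappa,\tau)$.

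**Theorem B.** For **every** $\omega\in DC(\kappa,\tau)$ and **every** $x$, the operator $H_x=\mathcal T_g+\lambda v(x+n\omega)$ has purely a.c. spectrum. The density of states measure is absolutely continuous, and

$$\operatorname{mes}\big(\operatorname{spec}H_x\,\triangle\,g(\mathbb T)\big)\le C|\lambda|^{1/(24m)}.$$

**Theorem C.** For every $\theta$ and almost every $\omega\in DC(\kappa,\tau)$, the operator $\widetilde H_\theta=\lambda\mathcal T_v+g(\theta+k\cdot\omega)$ has pure point spectrum. If $v\in\mathcal W^s$ with $s\ge s_0$, every eigenfunction is $O(|k|^{-s+s_0/2})$. Under (1.1), every eigenfunction is $O(e^{-c|k|^{\gamma/2}})$.

Theorem B contains Theorems 1.2 and 1.3 of [S], proves Shi's conjecture, and answers the small-coupling all-phases question of [WXZ]. Theorem A extends these conclusions to all dimensions.

Theorem C improves [S, Theorem 1.1] for one-phase potentials: Gevrey hopping becomes power-law hopping, and analyticity becomes finite smoothness. We do not claim power-law localization for general multi-phase $f$ or for each fixed frequency, and we do not optimize $s_0$.

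### Method

Duality expresses a spectral measure of $H_x$ as a phase average for $\widetilde H_\theta$. At energy resolution $\eta$, this average can be computed in a box far smaller than $1/\eta$. The eigenvalue curves of that box have low algebraic complexity. It follows that the Poisson regularizations of the spectral measure converge in $L^1$.

Complexity bounds for eigenvalue curves were used by Bourgain [B05] to estimate the measure of the spectrum. Goldstein and Schlag [GS] used finite-volume eigenvalue curves to study the density of states.

Theorem A uses the large deviation theorem of [S], quoted in §3. Theorems B and C use instead a normal form proved in §4. Its resonance removal follows Moser–Pöschel [MP] and Eliasson [E92]. A different reduction to finite dimension, for analytic hopping, appears in [LWYZ]. The frequency elimination in §6 follows Bourgain–Goldstein [BG].

## 2. A criterion for absolute continuity

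Let $\Lambda_R=[-R,R]^d\cap\mathbb Z^d$, and let $f_R$ be the Fourier partial sum of $f$ over $|\ell|\le R$. Let $M_R(\theta)$ be the restriction of $\widetilde H_\theta$ to $\Lambda_R$, with $f$ replaced by $f_R$. Put

$$u_{\theta,z}=(\widetilde H_\theta-z)^{-1}\delta_0,\qquad u^R_{\theta,z}=(M_R(\theta)-z)^{-1}\delta_0,$$

the latter extended by zero. Let $J$ be the interval $|E|\le1+\sum|\hat f_\ell|+\sum|\hat v_k|$. Its interior contains the spectra of all these operators.

We write $\mu_x$ for the spectral measure of $H_x$ at $\delta_0$, and $\mathcal P_\eta(E)=\eta/(\pi(E^2+\eta^2))$. Unmarked vector norms are $\ell^2$ norms.

### Duality

Let $\mathcal A$ be the Banach algebra of series $a=\sum a_{k\ell}V^kU^\ell$, $k\in\mathbb Z^d$, $\ell\in\mathbb Z^b$, with summable coefficients and the relation

$$U^\ell V^k=e(\ell\cdot\Omega k)V^kU^\ell.$$

It has contractive representations

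$$\begin{aligned}\tilde\pi_\theta:&\quad U^\ell\psi(n)=e(\ell\cdot(\theta+\Omega n))\psi(n),&&V^k\psi(n)=\psi(n-k),\\ \pi_x:&\quad U^\ell\psi(n)=\psi(n+\ell),&&V^k\psi(n)=e(k\cdot(x+\Omega^Tn))\psi(n).\end{aligned}$$

They send $h=f(U)+\lambda v(V)$ to $\widetilde H_\theta$ and to the transpose of $H_x$, respectively. Moreover,

$$\tilde\pi_\theta(a)(k,0)=\sum_\ell a_{k\ell}e(\ell\cdot\theta),\qquad \pi_x(a)(0,0)=\sum_ka_{k0}e(k\cdot x).\tag{2.1}$$

Apply this to $a=(h-z)^{-1}$ for large $|z|$, and continue analytically in $z$. For every non-real $z$, the continuous function $x\mapsto(H_x-z)^{-1}(0,0)$ then has Fourier coefficients $\int u_{\theta,z}(k)\,d\theta$. Thus, whenever $\int\|u_{\theta,z}\|_1d\theta<\infty$,

$$\int\frac{d\mu_x(E)}{E-z}=\int_{\mathbb T^b}\sum_ke(k\cdot x)\,u_{\theta,z}(k)\,d\theta\qquad\text{for every }x.\tag{2.2}$$

The coefficient $k=0$ shows that $\int\mu_x\,dx$ is the density of states measure of both families.

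### Finite matrices

**Lemma 1.** Let $P,F_1,F_2,F_3\in\mathbb R[X,Y]$ have degree at most $D$. Suppose that $P\ne0$ has no repeated factor involving $Y$. One can delete $O(D^2)$ points from the $X$-axis so that, over each remaining interval, the real zero set of $P$ consists of at most $D$ disjoint analytic graphs. Along each graph $P_Y\neq0$, and each $F_i$ is positive, negative or identically zero.

*Proof.* Delete the zeros of the leading coefficient and of the discriminant of $P$ with respect to $Y$. Also delete the zeros of $\operatorname{Res}_Y(P_0,F_i)$ for each irreducible factor $P_0$ of $P$ that involves $Y$ and does not divide $F_i$. These are nonzero polynomials in $X$ whose degrees sum to $O(D^2)$. Now apply the implicit function theorem. ∎

**Lemma 2.** Let $M(\theta)$, $\theta\in\mathbb T$, be a Hermitian matrix of size at most $B$, where $B\ge2$, with spectrum in $J$. Suppose that its entries are trigonometric polynomials of degree at most $B$. For a vector $\phi$ and a unit vector $\delta_0$, put

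$$\nu(S)=\operatorname{Re}\int\langle\phi,1_S(M(\theta))\delta_0\rangle\,d\theta,\qquad w=\sup_{E\in J}\int\|1_{[E-t,E+t]}(M(\theta))\delta_0\|\,d\theta,$$

where $t=\eta^{1/4}$ and $0<\eta<1$. Then, with an absolute exponent $C$,

$$\|(\mathcal P_\eta-\mathcal P_{\eta/2})*\nu\|_{L^1(J)}\le C_JB^C\|\phi\|\,(w+\eta^{1/4}).$$

*Proof.* Put $X=\tan\pi\theta$. Let $E_a$ be the distinct eigenvalues of $M(\theta)$, let $\Pi_a$ be the eigenprojections, and put $c_a=\operatorname{Re}\langle\phi,\Pi_a\delta_0\rangle$. By Cramer's rule, for real $Y$,

$$\sum_a\frac{c_a}{Y-E_a}=\operatorname{Re}\langle\phi,(Y-M(\theta))^{-1}\delta_0\rangle=\frac{Q(X,Y)}{P(X,Y)},$$

with coprime real polynomials $P,Q$ of degree $O(B^2)$. We may assume $Q\ne0$.

Outside $B^C$ values of $X$, the polynomials $P(X,\cdot)$ and $Q(X,\cdot)$ remain coprime. The roots of $P(X,\cdot)$ are then simple, and they are exactly the $E_a$ with $c_a\neq0$. So Lemma 1 applies to $P$. Along its graphs,

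$$c_a=Q/P_Y,\qquad E_a'=\frac{dE_a}{d\theta}=-\pi(1+X^2)P_X/P_Y.$$

Hence each of $E_a'-t$, $E_a'+t$ and $c_a'E_a'-c_aE_a''$ is a polynomial in $(X,E_a)$ of degree $O(B^2)$, divided by a power of $P_Y$. Use these three numerators in Lemma 1.

We find that $\nu$ is a sum of at most $B^C$ measures. Each is the image of $c_a\,d\theta$ under $E_a$ on an arc of one of two kinds.

*Slow arcs,* on which $|E_a'|\le t$. The image lies in an interval $I$ of length $t$, and $|c_a|\le\|\phi\|\,\|1_I(M)\delta_0\|$. The measure therefore has total variation at most $\|\phi\|w$. It contributes at most $2\|\phi\|w$.

*Fast arcs,* on which $|E_a'|>t$ and $c_a/E_a'$ is monotone. The measure has density $c_a/|E_a'|$, which is monotone on an interval in $J$ and zero elsewhere. The variation of this density is at most $4\|\phi\|/t$. The primitive of $\mathcal P_\eta-\mathcal P_{\eta/2}$ vanishing at infinity is bounded by $\min(1,\eta/|E|)$. Its $L^1$ norm on $J-J$ is thus at most $C_J\eta^{1/2}$. Integration by parts bounds the contribution by $C_J\|\phi\|\eta^{1/2}/t$.

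Summing over the arcs proves the lemma. ∎

### The criterion

Write $\theta=(\theta_1,\theta')$. Let $\mu^0$ be the image of Lebesgue measure under $f$.

**Proposition 3.** There is $C_0=C_0(d)$ with the following property. Suppose that for every small dyadic $\eta$ there are an integer $R=R(\eta)\geq2$ and a number $w(\eta)$ such that:

* **(a)** $\int_{\mathbb T^b}\|u_{\theta,z}-u^R_{\theta,z}\|_1\,d\theta\le\eta$ whenever $\operatorname{Re}z\in J$ and $\eta/2\le|\operatorname{Im}z|\le\eta$;
* **(b)** $\int_{\mathbb T}\|1_{[E-t,E+t]}(M_R(\theta))\delta_0\|\,d\theta_1\le w(\eta)$ for $t=\eta^{1/4}$, all $E\in J$ and all $\theta'$;
* **(c)** $S(\eta):=\sum_{\text{dyadic }\eta'\le\eta}R(\eta')^{C_0}\big(w(\eta')+\eta'^{1/4}\big)<\infty$.

Then every $H_x$ is purely a.c., and the density of states measure is absolutely continuous. For these $\eta$,

$$\int_{J\setminus\operatorname{spec}H_x}\mathcal P_\eta*\mu^0\,dE\le C\big(S(\eta)+|\lambda|\eta^{-2}\big).\tag{2.3}$$

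*Proof.* Fix $x$, and put $\phi(k)=e(-k\cdot x)$ on $\Lambda_R$. Let $\nu_{\theta'}$ be the measure of Lemma 2 for $M_R(\cdot,\theta')$. Apply (2.2) and (a) at $E\pm iy$, subtract, divide by $2\pi i$, and take real parts. This gives

$$\Big|\mathcal P_y*\mu_x-\int\mathcal P_y*\nu_{\theta'}\,d\theta'\Big|\le\eta\quad\text{on }J,\qquad y\in\{\eta/2,\eta\}.$$

Lemma 2, with $B=(2R+1)^d$ and $\|\phi\|=B^{1/2}$, now yields

$$\|\mathcal P_\eta*\mu_x-\mathcal P_{\eta/2}*\mu_x\|_{L^1(J)}\le CR^{C_0}(w(\eta)+\eta^{1/4}).$$

By (c), $\mathcal P_\eta*\mu_x$ converges in $L^1(J)$ along dyadic $\eta$. It also converges weakly to $\mu_x$. Hence $\mu_x$ has a density $\xi_x$, and $\|\xi_x-\mathcal P_\eta*\mu_x\|_{L^1(J)}\le CS(\eta)$.

The spectral measure of $H_x$ at $\delta_n$ is $\mu_{x+\Omega^Tn}$, so $H_x$ is purely a.c. The average $\int\mu_x\,dx$ is a.c. as well.

Finally, $\xi_x$ vanishes almost everywhere off the spectrum, and the resolvent identity gives $|\mathcal P_\eta*(\mu_x-\mu^0)|\le C|\lambda|\eta^{-2}$. This proves (2.3). ∎

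## 3. Proof of Theorem A

Let $G_N(z)$ be the resolvent of the restriction of $\widetilde H_\theta$ to $\Lambda_N$. We use the following part of [S, Theorem 3.1]. For exponential hopping see also [JLS].

> **Large deviation theorem.** Under the hypotheses of Theorem A there are $\sigma\in(0,\gamma/2)$, $\rho'>0$, $N_*$, $\lambda_0>0$, and sets $\mathcal G_\lambda$ with $\operatorname{mes}\mathcal G_\lambda\to1$ as $\lambda\to0$, with the following property. For $0<\lambda\le\lambda_0$, $\omega\in\mathcal G_\lambda$, $N\ge N_*$, $E\in\mathbb R$ and every $\theta'$, the bounds
> $$\|G_N(E)\|\le e^{N^{\gamma/2}},\qquad|G_N(E)(k,0)|\le e^{-\rho'|k|^\gamma}\quad(N/10\le|k|\le N)\tag{3.1}$$
> hold for all $\theta_1$ outside a set of measure at most $e^{-N^\sigma}$.

We verify the hypotheses of Proposition 3. All constants are uniform in $\lambda$ and $\omega$.

**Condition (a).** Let $\eta/2\le|\operatorname{Im}z|\le\eta$ and $N/10\le|k|\le N$. Put $F_\theta(z)=G_N(z)(k,0)$. This is a rational function $\sum c_a/(E_a-z)$ with real poles and $\sum|c_a|\le1$. Let

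$$dp(E)=\mathcal P_{|\operatorname{Im}z|}(E-\operatorname{Re}z)\,dE.$$

This is a probability measure with density at most $1/\eta$.

For $\zeta\in\mathbb C$ we have $\log|z-\zeta|\le\int\log|E-\zeta|\,dp(E)$, with equality for real $\zeta$. Factoring $F_\theta$ and using Jensen's inequality gives

$$|F_\theta(z)|^{1/4}\le\int|F_\theta(E)|^{1/4}dp(E).$$

The partial fraction expansion gives $\int|F_\theta|^{1/2}dp\le CN^d\eta^{-1/2}$.

Integrate in $\theta$. The set of $(\theta,E)$ where (3.1) fails has $d\theta\,dp$-measure at most $e^{-N^\sigma}$. Using Cauchy–Schwarz on that set, we get

$$\int|F_\theta(z)|^{1/4}d\theta\le e^{-cN^\gamma}+CN^{d/2}\eta^{-1/4}e^{-N^\sigma/2}.$$

Since $|F_\theta(z)|\le2/\eta$, it follows that

$$\int|F_\theta(z)|\,d\theta\le C\eta^{-1}e^{-N^\sigma/3}.\tag{3.2}$$

Now write $(\widetilde H_\theta-z)G_N(z)\delta_0=\delta_0+r$, where $r=\lambda1_{\Lambda_N^c}\mathcal T_vG_N(z)\delta_0$. For the entries of $G_N(z)\delta_0$ with $|k|\ge N/10$, use (3.2). For the others, use the bound $2/\eta$ and (1.1). The result is

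$$\int\|r\|_1d\theta\le C\eta^{-1}e^{-N^\sigma/4}.$$

The iterated commutators of $\widetilde H_\theta$ with the coordinate operators are bounded. Commuting $d$ times gives

$$\|\langle\cdot-k\rangle^d(\widetilde H_\theta-z)^{-1}\delta_k\|\le C\eta^{-d-1}.$$

By Cauchy–Schwarz, the resolvent has norm at most $C\eta^{-d-1}$ on $\ell^1$. Also $\|f-f_N\|_\infty\le Ce^{-cN}$. Altogether,

$$\int\|u_{\theta,z}-u^N_{\theta,z}\|_1d\theta\le C\eta^{-d-2}e^{-N^\sigma/4}.$$

Thus (a) holds for small $\eta$ with $R=\lceil|\log\eta|^{2/\sigma}\rceil$.

**Conditions (b) and (c).** Take $N=\lceil|\log\eta|\rceil\le R$ and $t=\eta^{1/4}$. If (3.1) holds, the same splitting of entries gives

$$(M_R(\theta)-E)G_N(E)\delta_0=\delta_0+r,\qquad\|r\|\le e^{-cN^\gamma}.$$

Hence

$$\|1_{[E-t,E+t]}(M_R(\theta))\delta_0\|\le te^{N^{\gamma/2}}+e^{-cN^\gamma}.$$

For the remaining $\theta_1$ the left side is at most $1$. So (b) holds with $w(\eta)=Ce^{-|\log\eta|^\sigma}$. Condition (c) follows because $\sum_ii^Ce^{-ci^\sigma}<\infty$. This proves assertions 1 and 2.

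**Assertion 3.** The critical set of $f$ is null. By Sard's theorem and the coarea formula, $\mu^0$ has a density $\xi^0$ that is positive almost everywhere on $f(\mathbb T^d)$. Moreover $\mathcal P_\eta*\mu^0\to\xi^0$ in $L^1$.

In (2.3), let $\lambda\to0$ and then $\eta\to0$. We obtain $\int_{J\setminus\operatorname{spec}H_x}\xi^0\to0$ uniformly, and hence $\operatorname{mes}(f(\mathbb T^d)\setminus\operatorname{spec}H_x)\to0$. Conversely, $\operatorname{spec}H_x$ lies within $\lambda\|v\|_\infty$ of the interval $f(\mathbb T^d)$. ∎

## 4. A normal form in finite smoothness

From now on we work in the one-phase model, with $\omega\in DC(\kappa,\tau)$. We allow $m\times m$ matrix coefficients in $\mathcal A$ and use the submultiplicative norms

$$|a|_N=\sum\|a_{k\ell}\|e^{(|k|+|\ell|)/N},\qquad|a|_\infty=\sum\|a_{k\ell}\|.$$

Put $h_N=g_N(U)+\lambda v_N(V)$, where $g_N,v_N$ are Fourier partial sums.

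**Proposition 4.** There are $p=p(m,\tau)$ and $a_m$ with the following property. Let $K\ge8p$, let $g,v\in\mathcal W^{2K}$, and let $g$ have type $m$. Let $N_0$ be sufficiently large, put $N_{j+1}=N_j^{3/2}$, and let $|\lambda|\le\lambda_0(N_0)$.

Then for every $z$ with $\operatorname{Re}z\in J$ and $|\operatorname{Im}z|\le1$, and every $N=N_j$, there are $\Phi,\Psi,W\in\mathcal A$ and a constant matrix $A$ such that

$$\Phi\,\big((h_N-z)\oplus I_{m-1}\big)\,\Psi=U-A+W,$$

$$\|A\|\le a_m,\qquad|\Phi^{\pm1}|_N,\ |\Psi^{\pm1}|_N\le N^p,\qquad|W|_N\le N^{-K}.$$

The thresholds for $N_0$ and $\lambda$ are uniform in $z$ and in $\omega\in DC(\kappa,\tau)$.

Below, $N^{O(1)}$ denotes a power of $N$ whose exponent is **independent of $K$**. In this section the exponent depends only on $m,\tau$. Later it may also depend on $d$. Constant factors are absorbed by enlarging $N_0$.

### The initial step

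Let $N=N_0$ and $F=g_N-z$. On the strip $|\operatorname{Im}\theta|\le10/N$, the derivatives of $F$ up to order $m+1$ are bounded independently of $N$. So, for large $N$ and a suitable sign, $\pm\operatorname{Re}F^{(r_i)}\ge c$ on the complex $10/N$-neighbourhood of a lift of $I_i$.

This neighbourhood is convex. By the Hermite–Genocchi formula, every divided difference of $F$ of order $r_i$ with nodes in it has modulus at least $c/r_i!$. This has two consequences.

* $F$ has $m'\le m$ zeros $\theta_a$ modulo $1$ in $|\operatorname{Im}\theta|<10/N$, counted with multiplicity.
* Within $1/N$ of every real point there is a real point where $|F|\ge cN^{-m}$. To see this, use nodes with spacing $1/(mN)$.

Put

$$q(u)=u^{m-m'}\prod_a(u-e(\theta_a)),\qquad\chi(\theta)=F(\theta)/q(e(\theta)).$$

The function $\chi$ is periodic, holomorphic and zero-free in the open strip. Choose $y\in[8/N,9/N]$ so that the lines $\operatorname{Im}\theta=\pm y$ stay at distance $c/N$ from all $\theta_a$. The maximum principle gives $|\chi|\le CN^m$ for $|\operatorname{Im}\theta|\le8/N$.

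Apply Harnack's inequality to $\log(CN^m/|\chi|)$ on discs of radius $8/N$ centred at the real points found above. It gives $|\chi|\ge cN^{-3m}$ for $|\operatorname{Im}\theta|\le1/N$. By Cauchy's estimates, $|\chi(U)^{\pm1}|_N\le CN^{3m+1}$.

Let $A$ be the companion matrix of $q$. The roots of $q$ have modulus at most $2$, so $\|A\|\le a_m-1$ for a suitable $a_m$. The standard row and column operations give

$$\mathcal E(u)\,(q(u)\oplus I_{m-1})\,\mathcal F(u)=u-A.$$

Here $\mathcal E^{\pm1},\mathcal F^{\pm1}$ are polynomial matrices whose degrees and coefficients are bounded in terms of $m$.

Take $\Phi=\mathcal E(U)(\chi(U)^{-1}\oplus I)$ and $\Psi=\mathcal F(U)$. Then $W=\lambda\Phi(v_N(V)\oplus0)\Psi$. The required bounds hold if $p\ge3m+2$ and $\lambda_0$ is small.

### The inductive step

**Lemma 5.** There is $p_1=p_1(m,\tau)\ge1$ with the following property. Let $K\ge2p_1$, let $N$ be large, and put $N'=N^{3/2}$. If $\|A\|\le a_m$ and $|W|_N\le N^{-K}$, then there are $\Phi_*,\Psi_*$ such that

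$$\Phi_*(U-A+W)\Psi_*=U-A'+W',$$

$$|\Phi_*^{\pm1}|_{N'},\,|\Psi_*^{\pm1}|_{N'}\le N^{p_1},\qquad\|A'\|\le\|A\|+N^{p_1-K},\qquad|W'|_{N'}\le N^{p_1-2K}.$$

*Proof.* We use two consequences of Cramer's rule for matrices of bounded norm and size at most $m$. First,

$$\|(u-A)^{-1}\|\le C\operatorname{dist}(u,\operatorname{spec}A)^{-m}\qquad(|u|\le2).\tag{4.1}$$

Second, if the spectra of $A_1$ and $A_2$ are $N^{-O(1)}$-separated, the Sylvester map $Y\mapsto YA_1-A_2Y$ has an inverse of norm $N^{O(1)}$.

Put $n=\lceil N^{5/4}\rceil$. The modes of $W$ with $|k|+|\ell|>n$ have total $|\cdot|_{N'}$-norm at most $e^{-N^{1/4}/2}$. They can be absorbed into $W'$ at the end, so we discard them. On elements of degree $O(n)$ we have $|\cdot|_{N'}\le2|\cdot|_\infty$.

*Step 1: locating resonances.* Choose $\beta\in[1/n,2/n]$ at distance at least $1/(4mn)$ from $|\log|\mu||$ for every eigenvalue $\mu$ of $A$. Call $\mu$ *central* if $|\log|\mu||<\beta$.

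Put $\delta=N^{-2\tau}$ and $n_i=(5m)^in$. Define a graph $\Gamma_i$ on the distinct central eigenvalues by joining $\mu$ and $\mu'$ if

$$|\mu-e(k\cdot\omega)\mu'|<\delta\quad\text{for some }|k|\le n_i.$$

These graphs increase with $i$, so $\Gamma_i=\Gamma_{i+1}$ for some $i\le m^2$. Fix such an $i$.

Adding the vectors $k$ along spanning trees gives $k_\mu\in\mathbb Z^d$, with $|k_\mu|\le mn_i$, such that the numbers $\tilde\mu=e(k_\mu\cdot\omega)\mu$ in each component lie within $m\delta$ of one another. For all central $\mu,\mu'$,

$$|\tilde\mu-e(k\cdot\omega)\tilde\mu'|\ge\delta\qquad(0<|k|\le3mn_i).\tag{4.2}$$

Indeed, within one component the left side is at least $\kappa(3mn_i)^{-\tau}-m\delta\ge\delta$. For different components, failure of (4.2) would give an edge of $\Gamma_{i+1}$ between them.

Taking $k=k_\mu-k_{\mu'}$ in (4.2) shows that $|\mu-\mu'|\ge\delta$ whenever $k_\mu\ne k_{\mu'}$.

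*Step 2: removing resonances.* Group the central eigenvalues by the value of $k_\mu$. Put the non-central ones in one further group, with shift $0$. Different groups are $N^{-O(1)}$-separated.

Bring $A$ to triangular form by a unitary matrix, with the groups consecutive. Remove the off-diagonal blocks by solving Sylvester equations. This leaves the diagonal blocks unchanged, so

$$S^{-1}AS=\bigoplus_\alpha A_\alpha,\qquad\|A_\alpha\|\le\|A\|,\qquad\|S^{\pm1}\|\le N^{O(1)}.$$

Let $k_\alpha$ be the shift of group $\alpha$. Put $Z=\bigoplus V^{k_\alpha}$ and $\Theta=\bigoplus e(k_\alpha\cdot\omega)$. Since $V^kUV^{-k}=e(-k\cdot\omega)U$,

$$\Theta ZS^{-1}(U-A+W)SZ^{-1}=D+\widetilde W,\qquad D=U-(A_c\oplus A_h).$$

Here $A_c$ has the eigenvalues $\tilde\mu$, the matrix $A_h$ has the non-central eigenvalues, and $\|A_c\oplus A_h\|\le\|A\|$. The modes of $\widetilde W$ satisfy $|\ell|\le n$ and $|k|\le3mn_i$. Also $|\widetilde W|_{N'}\le N^{O(1)-K}$.

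*Step 3: the linear equation.* We solve

$$\widetilde W=XD+DY+B,\qquad B\text{ constant},\qquad|X|_{N'},\,|Y|_{N'},\,\|B\|\le N^{O(1)-K}.\tag{4.3}$$

By (4.1) on the annulus $|\log|u||\le1/n$, the Laurent coefficients of $(u-A_h)^{-1}$ are at most $Cn^me^{-|\ell|/n}$. So $D^-=0\oplus(U-A_h)^{-1}$ satisfies $|D^-|_{N'}\le N^{O(1)}$. If $\Pi$ is the projection onto the central block, then

$$\widetilde W=(\widetilde WD^-)D+D(D^-\widetilde W\Pi)+\Pi\widetilde W\Pi.$$

It remains to treat $\Pi\widetilde W\Pi=\sum w_{k\ell}V^kU^\ell$ inside the central block.

Cauchy's formula on the two circles $|\log|u||=3/n$ gives $\|A_c^\ell\|\le Cn^m$ for $|\ell|\le n$. The finite geometric sum then gives, for either sign of $\ell$,

$$U^\ell-A_c^\ell=Q_\ell\,(U-A_c),\qquad|Q_\ell|_{N'}\le N^{O(1)}.$$

Up to an admissible term $XD$, we are therefore left with $\sum_kF_kV^k$, where $F_k=\sum_\ell w_{k\ell}A_c^\ell$.

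Put $B=F_0$. For $k\neq0$, (4.2) lets us solve

$$e(k\cdot\omega)Y_kA_c-A_cY_k=F_k,\qquad\|Y_k\|\le N^{O(1)}\|F_k\|.$$

Then $F_kV^k=DY_kV^k-e(k\cdot\omega)Y_kV^kD$. This proves (4.3).

*Step 4: conclusion.* We have

$$(1-X)(D+\widetilde W)(1-Y)=D+B+\big(XDY-X\widetilde W-\widetilde WY+X\widetilde WY\big).$$

The bracket has norm at most $N^{O(1)-2K}$. The factors $1-X$ and $1-Y$ are invertible by Neumann series. Take $A'=(A_c\oplus A_h)-B$. ∎

*Proof of Proposition 4.* Let $p=\max(2p_1,3m+2)$. Given the normal form at scale $N$, apply Lemma 5 and use the multipliers $\Phi_*\Phi$ and $\Psi\Psi_*$. They and their inverses have norm at most $N^{p+p_1}\le N'^p$.

Since $|h_{N'}-h_N|_{N'}\le CN^{-2K}$, the new error is at most

$$N^{p_1-2K}+CN^{3p-2K}\le N'^{-K}.$$

The total increase of $\|A\|$ is at most $\sum_jN_j^{p_1-K}\le1$. ∎

## 5. Proof of Theorem B

In this section and the next we impose finitely many lower bounds on $K$, depending only on $m,d,\tau$. We then set $s_0=2K$.

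**Proposition 6.** Let $N=N_j$ and $R=\lceil N^2\rceil$. Suppose that $\operatorname{Re}z\in J$ and $t=|\operatorname{Im}z|\in[N^{-K/20},1]$. Then

$$\sup_\theta\|u_{\theta,z}-u^R_{\theta,z}\|_1\le N^{-K/2},\tag{5.1}$$

$$\int t\,\|u^R_{\theta,z}\|_1\,d\theta\le N^{O(1)}t^{1/m}.\tag{5.2}$$

*Proof.* Put $T=(h-z)\oplus I_{m-1}$ and $D=U-A$. Since $|h-h_N|_\infty\le CN^{-2K}$, Proposition 4 gives

$$|\Phi T\Psi-D|_\infty\le2N^{-K}.$$

By self-adjointness, $\|\tilde\pi_\theta(T)^{-1}\|\le1/t$. Thus $\tilde\pi_\theta(D)$ has an inverse of norm at most $2N^{2p}/t$. This operator is block diagonal, so

$$\|(e(\theta)-A)^{-1}\|\le2N^{2p}/t\qquad\text{for all }\theta.\tag{5.3}$$

The $C^1$ norm of this function of $\theta$ is at most $N^{O(1)}t^{-2}$. The same bound therefore holds for the sum of the norms of its Fourier coefficients, which is $|D^{-1}|_\infty$. A Neumann series now shows that $T$ is invertible in $\mathcal A$, with

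$$|T^{-1}-\Psi D^{-1}\Phi|_\infty\le N^{O(1)-K}t^{-4}.\tag{5.4}$$

The element $D^{-1}$ has only modes with $k=0$. So the modes of $\Psi D^{-1}\Phi$ with $|k|>R$ have total norm at most $e^{-N}N^{O(1)}t^{-2}$. By (2.1), $u=u_{\theta,z}$ satisfies

$$\|1_{\Lambda_R^c}u\|_1\le N^{O(1)-K}t^{-4}.$$

Restricting the equation for $u$ to $\Lambda_R$ gives

$$\|(M_R-z)1_{\Lambda_R}u-\delta_0\|\le C\|1_{\Lambda_R^c}u\|+\|g-g_R\|_\infty/t.$$

Hence $\|u-u^R\|_1\le N^{O(1)-K}t^{-5}$. This proves (5.1) for large $K$.

By (4.1) and (5.3), and because $m\ge2$,

$$\int\|(e(\theta)-A)^{-1}\|\,d\theta\le C\int_0^1\min(N^{2p}/t,\ r^{-m})\,dr\le N^{O(1)}t^{-1+1/m}.$$

By (5.4), $\int\|u_{\theta,z}\|_1d\theta$ is at most $N^{2p}$ times this quantity, plus $1$. Together with (5.1), this proves (5.2). ∎

*Proof of Theorem B.* For small $\eta$, let $N=N_j$ be the first scale with $N^{-K/20}\le\eta/2$. Then $N\le(2/\eta)^{30/K}$. Take $R=\lceil N^2\rceil$.

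Condition (a) of Proposition 3 follows from (5.1). The spectral theorem gives

$$\|1_{[E-t,E+t]}(M_R(\theta))\delta_0\|\le\sqrt2\,t\,\|u^R_{\theta,E+it}\|.$$

So (5.2) gives (b) with $w(\eta)=N^{O(1)}\eta^{1/(4m)}$. For large $K$ we obtain $S(\eta)\le C\eta^{1/(8m)}$. Proposition 3 now proves both absolute continuity statements.

Since $g$ is Lipschitz, $\mu^0([E-\eta,E+\eta])\ge c\eta$ for $E\in g(\mathbb T)$. Thus $\mathcal P_\eta*\mu^0\ge c$ on $g(\mathbb T)$. Taking $\eta\asymp|\lambda|^{1/3}$ in (2.3) gives

$$\operatorname{mes}(g(\mathbb T)\setminus\operatorname{spec}H_x)\le C|\lambda|^{1/(24m)}.$$

The opposite difference has measure at most $2|\lambda|\|v\|_\infty$. ∎

## 6. Proof of Theorem C

We first prove a version of the steep-line lemma of [BG].

**Lemma 7.** Let $P(\alpha,y)$ be a real trigonometric polynomial on $\mathbb T^2$ of degree at most $B$, where $B\ge2$. Let $0<\delta<1$. Let $\mathcal L$ be a finite family of maps $\alpha\mapsto l\alpha+c$ with $l\in\mathbb Z$ and $|l|\ge L\ge1$. Then the set of $\alpha$ such that

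$$\operatorname{mes}\{y:P(\alpha,y)\ge0\}\le\delta\quad\text{and}\quad P(\alpha,l\alpha+c)\ge0\text{ for some map in }\mathcal L$$

has measure at most $B^C(L^{-1}+\delta\,\#\mathcal L)$, with $C$ absolute.

*Proof.* We may assume $P\not\equiv0$. For such an $\alpha$, the point $l\alpha+c$ lies within $\delta$ of a zero of $P(\alpha,\cdot)$.

Use the coordinates $X=\tan\pi\alpha$, $Y=\tan\pi y$, and let $\bar P$ be the square-free part of the numerator of $P$. A zero curve $y=\varphi(\alpha)$ has slope

$$\varphi'=-\frac{(1+X^2)\bar P_X}{(1+Y^2)\bar P_Y}.$$

Apply Lemma 1 to $\bar P$ and the numerators of $\varphi'\pm L/2$. Apart from finitely many $\alpha$, the zero set of $P$ is covered by $B^C$ graphs over intervals, including the line $y=1/2$. On each graph $|\varphi|\le1/2$, and either $|\varphi'|>L/2$ throughout or $|\varphi'|\le L/2$ throughout.

A graph of the first kind lies over an interval of length at most $2/L$. On a graph of the second kind, $l\alpha+c-\varphi(\alpha)$ is monotone, with derivative of modulus between $|l|/2$ and $2|l|$. It is therefore within $\delta$ of an integer on a set of measure at most $20\delta$. Sum over the graphs and the maps. ∎

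Fix $\theta$, and let $v\in\mathcal W^s$ with $s\ge2K$.

### Step 1: generalized eigenfunctions

It suffices to prove the stated decay for all nonzero solutions of

$$\widetilde H_\theta\psi=E\psi,\qquad E\in J,\qquad|\psi(n)|\le C\langle n\rangle^d.\tag{6.1}$$

We recall the standard argument. Let $\tilde\mu_{nn'}$ be the matrix spectral measures of $\widetilde H_\theta$, and put $\tilde\mu=\sum\langle n\rangle^{-2d}\tilde\mu_{nn}$. For $\tilde\mu$-almost every $E$, the matrix $F_{nn'}=d\tilde\mu_{nn'}/d\tilde\mu$ is positive semidefinite and satisfies $\sum\langle n\rangle^{-2d}F_{nn}=1$.

Thus $F\ne0$ and $|F_{nn'}|\le\langle n\rangle^d\langle n'\rangle^d$. Since $v\in\mathcal W^d$, the columns of $F$ solve (6.1) for almost every $E$. If all solutions of (6.1) lie in $\ell^2$, then $\tilde\mu$ is carried by the countable set of eigenvalues.

### Step 2: a local inequality

For $N=N_j$, put

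$$R=\lceil N^2\rceil,\qquad\eta=N^{-K/20},\qquad\delta=\eta^{1/(3m)},\qquad q(y,E)=\eta\|u^R_{y,E+i\eta}\|\le1.$$

Let $\psi$ solve (6.1). Fix $n$, and put $y=\theta+n\cdot\omega$ and $z=E+i\eta$. Define $r$ by

$$(\widetilde H_y-z)u^R_{y,z}=\delta_0+r.$$

By (5.1), $\|r\|_1\le CN^{-K/2}$. Pair this equation with $\psi(n+\cdot)$, which solves the eigenvalue equation for $\widetilde H_y$. We obtain

$$|\psi(n)|\le\sum_k\mathcal K_n(k)|\psi(n+k)|,\qquad\mathcal K_n=\eta|u^R_{y,z}|+|r|.\tag{6.2}$$

Outside $\Lambda_R$ we have $r=\lambda\mathcal T_vu^R_{y,z}$. Also $\|u^R_{y,z}\|_1\le N^{O(1)}/\eta\le N^{K/10}$. Therefore

$$\sum_k\mathcal K_n(k)\le N^{O(1)}q(y,E)+CN^{-K/2},\qquad\sum_{|k|>2R}|k|^s\mathcal K_n(k)\le C_sN^{K/10}.\tag{6.3}$$

### Step 3: eliminating the energy

Choose $n_0$ with $\psi(n_0)\ne0$, and put $y_0=\theta+n_0\cdot\omega$. By (6.1)–(6.3),

$$|\psi(n_0)|\le C_\psi\Big(N^{O(1)}\big(q(y_0,E)+N^{-K/2}\big)+N^{K/10}R^{d-s}\Big).$$

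So $q(y_0,E)\ge N^{-O(1)}$ for all large $j$. It follows that $M_R(y_0)$ has an eigenvalue $E'$ with $|E-E'|\le N^{O(1)}\eta$.

The spectral theorem gives $q(y,E)\le(1+|E-E'|/\eta)\,q(y,E')$. Hence, for all large $j$ and all $y$,

$$q(y,E)^2\le N^{O(1)}Q_j(\omega,y),\qquad Q_j(\omega,y):=\sum_{E'\in\operatorname{spec}M_R(y_0)}q(y,E')^2,\tag{6.4}$$

where eigenvalues are counted with multiplicity. The function $Q_j$ depends on $\theta$ and $n_0$, but not otherwise on $\psi$ or $E$.

### Step 4: eliminating frequencies

Fix $n_0\in\mathbb Z^d$, and take $j$ with $N\ge|n_0|$. For $\omega\in DC(\kappa,\tau)$, (5.2) and $q\le1$ give $\int Q_j\,dy\le N^{O(1)}\delta^3$. For large $K$, Chebyshev's inequality yields

$$\operatorname{mes}\{y:Q_j(\omega,y)\ge\delta\}\le\delta.$$

Let $\Pi_0$ be the projection onto $\delta_0$. Then

$$Q_j=\eta^2\operatorname{tr}\Big[(I\otimes\Pi_0)\Big(\big(I\otimes M_R(y)-M_R(y_0)\otimes I\big)^2+\eta^2\Big)^{-1}\Big].$$

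The matrix being inverted is positive definite. By Cramer's rule, $\{Q_j\ge\delta\}=\{P_j\ge0\}$ for a real trigonometric polynomial $P_j(\omega,y)$ of degree $N^{O(1)}$.

Let $a\ge5$. For each $i\le d$, freeze the coordinates of $\omega$ other than $\omega_i$. Apply Lemma 7 to the maps $\omega_i\mapsto\theta+n\cdot\omega$ with $N^a\le|n|=|n_i|\le N^{3a/2}$. By Fubini's theorem, the set of $\omega\in DC(\kappa,\tau)$ for which

$$Q_j(\omega,\theta+n\cdot\omega)\ge\delta\quad\text{for some }n\text{ with }N^a\le|n|\le N^{3a/2}\tag{6.5}$$

has measure at most

$$N^{O(1)}\big(N^{-a}+N^{3ad/2}N^{-K/(60m)}\big).$$

The exponent $O(1)$ is independent of $a$ and $K$. Choose first $a$ and then $K$ so that this bound is at most $N^{-1}$.

Apply the Borel–Cantelli lemma, and take the union of the resulting null sets over $n_0$. For almost every $\omega\in DC(\kappa,\tau)$ and every $n_0$, (6.5) holds for only finitely many $j$.

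### Step 5: decay

Fix such an $\omega$ and a solution of (6.1). For large $|n|$, choose $j$ with $N_j^a\le|n|<N_{j+1}^a$. By (6.3), (6.4) and the failure of (6.5),

$$\sum_k\mathcal K_n(k)\le N^{O(1)}\delta^{1/2}+CN^{-K/2}\le|n|^{-1},$$

provided $K$ is large in terms of $a$.

Since $a\ge5$, we have $2R\le|n|^{1/2}$. By (6.1) and (6.3), the terms of (6.2) with $|k|>|n|/2$ contribute at most $CN^{K/10}|n|^{d-s}\le C|n|^{K-s}$. Thus, for all large $|n|$,

$$|\psi(n)|\le|n|^{-1}\max_{|k|\le|n|/2}|\psi(n+k)|+C|n|^{K-s}.$$

This improves any bound $\psi=O(|n|^\beta)$ to $\psi=O(|n|^{\max(\beta-1,K-s)})$. Starting from $\beta=d$, finitely many applications give

$$\psi(n)=O(|n|^{K-s})=O(|n|^{-s+s_0/2}).$$

Since $s-K\ge K>d$, we have $\psi\in\ell^2$. By Step 1, the spectrum is pure point.

Under (1.1), split (6.2) at $|k|=|n|^{1/2}$ instead. This gives

$$|\psi(n)|\le\tfrac12\max_{|k|\le|n|^{1/2}}|\psi(n+k)|+e^{-c|n|^{\gamma/2}}$$

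for large $|n|$. Iterate $\lfloor|n|^{1/2}/4\rfloor$ times. All points reached have norm between $|n|/2$ and $2|n|$, so $\psi(n)=O(e^{-c'|n|^{\gamma/2}})$. ∎
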